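\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\thistheoremname}{}
\newtheorem*{genericthm*}{\thistheoremname}
\newenvironment{namedthm*}[1]
{\renewcommand{\thistheoremname}{#1}\begin{genericthm*}}{\end{genericthm*}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\an}{\mathrm{an}}
\newcommand{\anexp}{\mathrm{an,exp}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
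\newcommand{\cW}{\mathcal W}
\newcommand{\oo}{\mathfrak o}
\newcommand{\ii}{\mathfrak i}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\kk}{\boldsymbol k}
\renewcommand{\preceq}{\preccurlyeq}
\renewcommand{\succeq}{\succcurlyeq}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\title{Model completeness for transseries with the shift, restricted analytic functions, and exponentiation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\T$ be the ordered valued field of logarithmic-exponential transseries and let $\sigma$ be the shift $f(x)\mapsto f(x+1)$. We show that the expansion of $\T$ by $\sigma$, all restricted analytic functions, and the exponential function is model complete, and we axiomatize its theory. The structure induced on the real numbers is exactly $\R_{\anexp}$. The same results hold for composition with any transseries $g\neq x$ of exponentiality zero, whereas composition with $\log x$ defines the integers.
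\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
\noindent
Aschenbrenner, van den Dries, and van der Hoeven~\cite{ADH17} proved that the field $\T$ of logarithmic-exponential transseries is model complete as an ordered valued differential field. The field $\T$ has two further kinds of natural structure. It expands to a model $\T_{\anexp}$ of the o-minimal theory $T_{\anexp}$~\cite{DMM97}, and it has a composition law~\cite{DMM01}. Kaplan~\cite{Ka22} introduced $H_T$-fields in order to bring the first kind into the theory, and he conjectured that the differential field $\T_{\anexp}$ is model complete.

\medskip\noindent
In this article, we prove the counterpart of this conjecture in which a composition operator takes the place of the derivation. The basic case is the shift $\sigma f\coloneqq f\circ(x+1)$. Just as the differential field $\T_{\anexp}$ is a setting for the asymptotics of differential equations, $(\T_{\anexp},\sigma)$ is a setting for the asymptotics of recurrences, such as
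\[
y(x+1)=xy(x),\qquad y(x+1)=\sin y(x),\qquad y(x+2)=y(x+1)+\exp\big(-y(x)\big).
\]
We work with a discrete version of $H_T$-fields. Let $K\models T_{\anexp}$ and let $\sigma$ be an automorphism of $K$ such that $\sigma x=x+1$ for some $x\in K$. Write $C$ for the fixed field of $\sigma$, write $\cO$ for the convex hull of $C$, and write $\oo$ for the maximal ideal of $\cO$. We call $K$ a \textbf{shift field} if
\begin{enumerate}
\item[(S1)] $\sigma f>f$ whenever $f>C$,
\item[(S2)] $\cO=C+\oo$, and
\item[(S3)] $\sigma^nf<\exp f$ whenever $f>C$ and $n\in\N$.
\end{enumerate}
Our language consists of the language of $T_{\anexp}$, a symbol for $\sigma$, and a symbol $\preceq$ for the dominance relation of $\cO$. It has no symbol for the derivation.

\subsection*{Earlier work}
On the differential side, the closest result is Kaplan's theorem that the differential field $\T$ remains model complete after adding $\exp$, or $\exp$ together with the restricted sine and cosine~\cite{Ka26}. On the difference side, Durhan and Onay~\cite{DO15} proved a relative quantifier elimination theorem for $\sigma$-henselian valued difference fields, and Rideau~\cite{Ri17} proved one in the presence of analytic structure. These theorems require linear difference equations to be solvable in the residue field. This fails for $\T$, whose residue field is $\R$ with the identity automorphism. Durhan and Onay do apply their theorem to $(\T,\sigma)$ with a much coarser valuation. This reduces its theory to those of a value group and of a residue field which is again a difference field of transseries.

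\subsection*{Outline and overview of results}
Section~\ref{sec:prelims} lists the facts that we need about $T_{\an}$ and about $H$-fields. In Section~\ref{sec:shift}, we associate to each shift field $K$ an $H$-field $\dot K$, which records the elements that vary more slowly than all powers of $x$. We call $K$ \emph{closed} if it satisfies a form of Hensel's lemma and $\dot K$ is $\omega$-free and newtonian. In Section~\ref{sec:T}, we show that $(\T_{\anexp},\sigma)$ is closed. Here is the main result.

\begin{namedthm*}{Theorem~\ref{thm:main}}
The theory of closed shift fields is complete and model complete. It is the theory of $(\T_{\anexp},\sigma)$.
\end{namedthm*}

\noindent
The proof is an embedding argument whose overall plan is that of~\cite[Chapter 16]{ADH17}. Immediate extensions are treated in Section~\ref{sec:immediate}. Given a pseudolimit $y$, we look for the least $r$ such that the approximations to $y$ fail to determine the o-minimal type of $(y,\sigma y,\ldots,\sigma^ry)$. Kaplan used a similar idea for $T$-derivations in~\cite{Ka21}. This produces an equation $\sigma^ry=G(y,\ldots,\sigma^{r-1}y)$, which has to be solved by a pseudolimit inside a given closed shift field. When the approximations improve quickly enough, Newton's method does this. When they do not, we show that $G$ is so close to a polynomial that the results of~\cite{ADH17}, applied in $\dot K$, provide a starting point for Newton's method. The remaining extensions are treated in Section~\ref{sec:other}. In Section~\ref{sec:mc}, we prove the main theorem and draw some consequences.

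\begin{namedthm*}{Corollary~\ref{cor:definable}}
Every subset of $\R^n$ which is definable with parameters in $(\T_{\anexp},\sigma)$ is definable in $\R_{\anexp}$. Every definable subset of $\T$ contains or is disjoint from some interval $(f,+\infty)$.
\end{namedthm*}

\noindent
For example, take a system of $\R_{\anexp}$-definable recurrences, with inequalities and asymptotic side conditions, which depends on finitely many real parameters. The parameters for which the system has a transseries solution form a set definable in $\R_{\anexp}$, so this set has finitely many connected components. Finally, we consider other composition operators.

\begin{namedthm*}{Corollary~\ref{cor:composition}}
Let $g\in\T$ with $g>\R$ and $g\neq x$, and set $\tau f\coloneqq f\circ g$. If $g$ has exponentiality zero, then $(\T_{\anexp},\tau)$ is model complete and satisfies the conclusions of Corollary~\ref{cor:definable}. If $g=\log x$, then $(\T_{\anexp},\tau)$ defines $\Z$.
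\end{namedthm*}

\section{Preliminaries}\label{sec:prelims}

\subsection{Notation and conventions}
Let $\cL_{\an}$ be the language of ordered rings together with symbols for the restricted analytic functions, multiplicative inversion, and $n$th roots. In this language, $T_{\an}$ eliminates quantifiers and is universally axiomatized~\cite{DMM94}. Hence the $\cL_{\an}$-substructure $F\langle A\rangle$ generated by $F\cup A$ is its definable closure. The theory $T_{\anexp}$ is model complete~\cite{DMM94}. We write $\log_n$ and $\exp_n$ for iterates.

\medskip\noindent
For a valued field $F$, we write $\cO_F$, $\oo_F$, and $\Gamma_F$ for its valuation ring, maximal ideal, and value group, and $v$ for its valuation. We drop the subscripts for the ambient field. The relations $f\preceq g$, $f\prec g$, $f\asymp g$, and $f\sim g$ mean $vf\geq vg$, $vf>vg$, $vf=vg$, and $f-g\prec f$, respectively. A \textbf{ball over $F$} is a set $\{z:z-a\prec m\}$ with $a\in F$ and $m\in F^\times$. The \textbf{cube of radius $\eta$} around an $n$-tuple $u$ is $u+\eta\oo^n$.

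\subsection{Valued models of $T_{\an}$}
Every convex subring of a model of $T_{\an}$ is $T_{\an}$-convex. The following consequences of the Wilkie inequality are in~\cite[Section 2]{Ka22}; see Fact 2.2, Lemmas 2.3 and 2.10, Proposition 2.6, and Corollary 2.11 there. For (4), apply Proposition 2.6 both to $\Psi$ and to its local inverse.

\begin{fact}\label{fact:an}
Let $K,L\models T_{\an}$ be equipped with convex valuation rings, let $F\subseteq K$ be a substructure, and let $\imath\colon F\to L$ be a valued $\cL_{\an}$-embedding.
\begin{enumerate}
\item Let $(w_i)$ be a family in $K^>$ whose values are $\Q$-linearly independent over $\Gamma_F$. Then $F\langle (w_i)\rangle$ has value group $\Gamma_F\oplus\bigoplus_i\Q vw_i$ and the same residue field as $F$. If $\tilde w_i\in L^>$ and $vw_i\mapsto v\tilde w_i$ defines an ordered group embedding over $\Gamma_F$, then $\imath$ extends to a valued $\cL_{\an}$-embedding with $w_i\mapsto\tilde w_i$.
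\item Let $y\in K\setminus F$. Then $F\langle y\rangle$ is immediate over $F$ if and only if $v(y-F)$ has no largest element. This holds if $y$ lies in each member of a family of balls over $F$ with no common point in $F$. In that case, if $\tilde y\in L$ lies in the corresponding balls, then $\imath$ extends to a valued $\cL_{\an}$-embedding with $y\mapsto\tilde y$.
\item If $c\preceq1$ and the residue of $c$ is not in the residue field of $F$, then $F\langle c\rangle$ has value group $\Gamma_F$, and its residue field is generated over that of $F$ by the residue of $c$.
\item If $\Psi$ is $\cL_{\an}(F)$-definable and $w,\Psi(w)\in K^\times$ have values outside $\Gamma_F$, then $w\Psi'(w)\asymp\Psi(w)$.
\end{enumerate}
\end{fact}

\begin{fact}[\cite{DMM94}, Theorem 4.1]\label{fact:exp}
Let $K,L\models T_{\anexp}$, where $L$ is $|K|^+$-saturated, and let $F$ be an $\cL_{\an}$-substructure of $K$ which is closed under $\log$. Then every $\cL_{\an}$-embedding $F\to L$ which respects $\log$ extends to such an embedding of $K$.
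\end{fact}

\subsection{Convergent power series}
Let $F\subseteq M$ be models of $T_{\an}$, where $M$ has a nontrivial convex valuation. Let $\ii\supseteq\oo$ consist of the $u\in M$ with $|u|<1/n$ for all $n>0$. A convergent power series over $\R$ can be evaluated at tuples from $\ii$. An \textbf{$F$-series} is a function on $\ii^n$ of the form
\[
f(u)\ =\ c\,\Phi(b,u),\qquad c\in F,\quad b\in(F\cap\ii)^k,\quad\Phi\in\R\{X,U\}.
\]
Every element of $F$ of absolute value at most $1$ lies in $\R+(F\cap\ii)$, so the $F$-series form an $F$-algebra. This algebra is closed under partial derivatives and under affine substitutions with coefficients in $\oo_F$. The next lemma rests on the finiteness argument of Denef and van den Dries~\cite{DD88}. We set $\|0\|\coloneqq0$.

\begin{lemma}\label{lem:series}
Let $f$ be a nonzero $F$-series. There are $\|f\|\in F^>$ and $d\in\N$ with the following properties:
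\begin{enumerate}
\item $f$ has a representation as above with $c=\|f\|$, so $f$ and its partial derivatives of all orders are $\preceq\|f\|$ on $\ii^n$;
\item if $0<\eta\preceq1$ and $f\preceq\rho$ on a cube of radius $\eta$ contained in $\oo^n$, then $\|f\|\preceq\rho\eta^{-d}$.
\end{enumerate}
In particular, if $f\preceq\rho$ on $\oo^n$, then $\|f\|\preceq\rho$.
\end{lemma}
\begin{proof}
Write $\Phi=\sum_\alpha g_\alpha(X)U^\alpha$. Finitely many $g_{\alpha_i}$ generate the ideal of $\R\{X\}$ generated by all $g_\alpha$. By faithful flatness, $\Phi=\sum_ig_{\alpha_i}\Phi_i$ with $\Phi_i\in\R\{X,U\}$. Let $\alpha$ be an $\alpha_i$ with $|g_{\alpha}(b)|$ maximal, and put $\|f\|\coloneqq|cg_\alpha(b)|$ and $d\coloneqq|\alpha|$. The quotients $g_{\alpha_i}(b)/g_\alpha(b)$ lie in $\R+(F\cap\ii)$, which gives (1). Since $|\partial^\alpha f(0)|=\alpha!\|f\|$, this representation also shows that $|\partial^\alpha f|\geq\|f\|/2$ on $\ii^n$. For (2), take the finite difference of $f$ of multi-order $\alpha$ with step $h\prec\eta$ inside the cube. The mean value theorem gives $\|f\|h^d\preceq\rho$. This holds for every nonzero $h\prec\eta$, and the value group is divisible, so $\|f\|\eta^d\preceq\rho$.
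\end{proof}

\subsection{$H$-fields}
For $\omega$-freeness and newtonianity we refer to~\cite{ADH17}. Both properties are invariant under multiplying the derivation by a positive element. Outside of Section~\ref{sec:T}, they are used only through the following fact, where $g^\dagger\coloneqq g'/g$.

\begin{fact}[\cite{ADH17}]\label{fact:ADH}
Let $\kk$ be an ungrounded $H$-field with nontrivial valuation.
\begin{enumerate}
\item $\kk$ is $\omega$-free if it is an increasing union of grounded $H$-subfields or of $\omega$-free $H$-subfields. It is also $\omega$-free if it has an $\omega$-free $H$-field extension $\kk_1$ with $\Gamma_{\kk}^<$ cofinal in $\Gamma_{\kk_1}^<$.
\item If $\kk$ is $\omega$-free, then for each $s\in\kk$ there is $g\succ1$ in $\kk$ with $s-g^{\dagger\dagger}\succeq g^\dagger$.
\item If $\kk$ is $\omega$-free and real closed, then every immediate differentially algebraic $H$-field extension of $\kk$ is $\omega$-free and embeds over $\kk$ into every newtonian $H$-field extension of $\kk$.
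\end{enumerate}
\end{fact}

\noindent
For (1), see Corollaries 11.7.8 and 11.7.15 of~\cite{ADH17}; the last assertion of (1) is immediate from the definition. For (2), see Corollaries 11.6.1 and 11.7.3. The extension in (3) is $\omega$-free by Theorem 13.6.1. By Theorem 14.0.1, it has an immediate differentially algebraic newtonian extension, and this is a newtonization of $\kk$ by Corollary 14.5.4.

\section{Shift fields}\label{sec:shift}
\noindent
In this section, $K$ is a shift field and $\Delta\coloneqq\sigma-1$. The fixed field $C$ is definably closed, so it is an elementary substructure of $K$ as a model of $T_{\anexp}$. In particular, $1\prec\log g\prec g^{1/n}$ for $g>C$ and $n>0$. We fix $x\in K$ with $\Delta x=1$. It is unique up to an additive constant, and $x>C$ by (S1) and (S2). A \textbf{scale} is an element $t>C$ with $t\preceq x$.

\begin{lemma}\label{lem:basic}
Let $f,g\in K$.
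\begin{enumerate}
\item If $g>C$, then $f\prec g\Rightarrow\Delta f\prec\Delta g$ and $f\preceq g\Rightarrow\Delta f\preceq\Delta g$. If $f\prec1$, then $|\sigma f|\leq|f|$.
\item If $f>0$ and $\log f\preceq x$, then $\sigma f\asymp f$ and $\Delta f\asymp f\Delta\log f$. If $\log f\prec x$, then $\sigma f\sim f$ and $\Delta f=(1+\eta)f\Delta\log f$ with $\eta\preceq\Delta\log f$.
\item If $s\preceq t$ are scales, then $t^{-2}\prec\Delta s/\Delta t\preceq1$. In particular, $\log\Delta s-\log\Delta t\preceq\log t$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $f\prec g$, then $g+cf>C$, and so $\Delta g+c\Delta f>0$, for all $c\in C$. If $f\preceq g$, then $f-cg\prec g$ for some $c\in C$. For the last part of (1), apply (S1) to $1/|f|$. Part (2) follows from (1) and the identity $\sigma f/f=\exp(\Delta\log f)$. For (3), note that $\Delta t/t^2\asymp\Delta(1/t)\prec\Delta s\preceq\Delta t$.
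\end{proof}

\subsection{Linear operators}
Let $K[\sigma]$ be the ring of linear difference operators over $K$. For $B\in K[\sigma]$ and $m\in K$, we write $B(m)$ for the value of $B$ at $m$ and $B\circ m$ for the operator $y\mapsto B(my)$. For a scale $t$, set
\[
\theta_t\ \coloneqq\ (\Delta t)^{-1}\Delta,\qquad\text{so}\qquad\theta_t\circ m\ =\ \sigma(m)\theta_t+\theta_t(m).
\]
Each $B\in K[\sigma]$ is uniquely a sum $\sum_jb_j\theta_t^j$, and we put $\|B\|_t\coloneqq\max_j|b_j|$. Note that $|B(m)|\leq\|B\circ m\|_t$.

\begin{lemma}\label{lem:norm}
Let $t$ be a scale and let $B,B_1\in K[\sigma]$ be nonzero, with $B$ of order at most $r$.
\begin{enumerate}
\item $\|BB_1\|_t\asymp\|B\circ m\|_t$ for $m=\|B_1\|_t$, and $\|\theta_tB\|_t\succeq\|B\|_t$.
\item $m\prec m'\Longleftrightarrow\|B\circ m\|_t\prec\|B\circ m'\|_t$.
\item Let $F=\sigma F$ be a subfield containing $\Delta t$ and the coefficients of $B$. For each $f\in F^\times$, there is $m\in F^\times$ with $\|B\circ m\|_t\asymp f$.
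\item If $\log|m|\preceq t$, then $\|B\circ m\|_t\asymp m\|B\|_t$.
\item If $s\preceq t$ is a scale, then $t^{-2r}\|B\|_t\preceq\|B\|_s\preceq\|B\|_t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\theta\coloneqq\theta_t$ and $\phi\coloneqq\Delta t\preceq1$. We have $\theta(\cO)\subseteq\oo$, and $\sigma$ acts trivially on $\cO/\oo$. Hence the operators of norm $\preceq1$ form a ring $\cO[\theta]$, those of norm $\prec1$ form a two-sided ideal $\oo[\theta]$, and the quotient is the polynomial ring $C[\theta]$. Thus, right multiplication by an operator of norm $\asymp1$ preserves norms up to $\asymp$, and right multiplication by an element of $\oo$ strictly decreases them. This gives (2) and the first part of (1). For the second part, use that $m=\sigma(m)-\phi\theta(m)\preceq\|\theta\circ m\|_t$.

For (3), we use adjoints, as is done for differential operators in~\cite[Chapter 5]{ADH17}. The operator $\sigma=1+\phi\theta$ has norm $\asymp1$, so we may extend the norm, up to $\asymp$, to $K[\sigma^{\pm1}]$ by $\|B\sigma^{-k}\|_t\asymp\|B\|_t$. Since $\sigma\phi\asymp\phi$ by Lemma~\ref{lem:basic}, conjugation by $\sigma$ preserves $\cO[\theta]$. So the operators in $K[\sigma^{\pm1}]$ of norm $\preceq1$ again form a ring, in which those of norm $\prec1$ form the ideal generated by $\oo$. Let $*$ be the anti-involution of $K[\sigma^{\pm1}]$ which fixes $K$ and sends $\sigma$ to $\phi^{-1}\sigma^{-1}\circ\phi$. Then $\theta^*=-\theta\sigma^{-1}$, so $*$ preserves this ring and this ideal. As $(f^{-1}B\circ m)^*=mB^*\circ f^{-1}$, we may take $m\coloneqq\|B^*\circ f^{-1}\|_t^{-1}$.

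In (4), Lemma~\ref{lem:basic} gives $m^{\mp1}\theta\circ m^{\pm1}\in\cO[\theta]$, so conjugation by $m$ is an automorphism of $\cO[\theta]$. In (5), we have $\theta_t=w\theta_s$ with $t^{-2}\prec w\preceq1$. Hence $\cO[\theta_t]\subseteq\cO[\theta_s]$, and $\|\theta_s^j\|_t\asymp w^{-j}\preceq t^{2j}$ by (1) and (4).
\end{proof}

\noindent
A subfield $F$ is \textbf{cofinal} in $K$ if for every $f\in K$ with $f>C$, there is $g\in F$ with $C<g<f$.

\begin{corollary}\label{cor:sum}
Let $F=\sigma F$ be a cofinal subfield of $K$. If $y\succ1$ and $\Delta y\in F$, then $vy\in\Gamma_F$.
\end{corollary}
\begin{proof}
Arrange that $y>0$ and take a scale $t\in F$ with $t\preceq\log y$. Then $\Delta y/\sigma y=1-\exp(-\Delta\log y)\succeq\Delta t$, so the operator $\Delta\circ y=(\sigma y)(\Delta t)\theta_t+\Delta y$ has norm $\asymp\Delta y$. Now apply parts (2) and (3) of Lemma~\ref{lem:norm}.
\end{proof}

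\subsection{The flat residue field}
Consider the convex subring
\[
\dot\cO\ \coloneqq\ \{f\in K:f\preceq1\text{ or }\log|f|\prec\log x\},
\]
with maximal ideal $\dot\oo$, residue field $\dot K$, and residue map $f\mapsto\dot f$. We give $\dot K$ the induced ordering and the valuation ring $\cO/\dot\oo$. If $f$ is a unit of $\dot\cO$, then $x\Delta f\prec f$ by Lemma~\ref{lem:basic}. If $f=\pm g^2\in\dot\oo$, then $x\Delta f=\pm(\sigma g+g)x\Delta g\preceq g$. So $x\Delta$ preserves $\dot\cO$ and $\dot\oo$, and $\sigma$ acts trivially on $\dot K$.

\medskip\noindent
For a scale $t\preceq\log x$, the element $x\Delta t$ is a unit of $\dot\cO$ by Lemma~\ref{lem:basic}(3). Therefore, $\theta_t$ induces a \emph{derivation} on $\dot K$. Any two of these derivations differ by a positive factor, and we use $t=\log x$ unless we say otherwise. For a positive unit $f$, the derivative of the residue of $\log f$ is $\dot f^\dagger$. If also $f\not\asymp1$, then $|\log f|$ is a scale $\prec\log x$, so $\dot f^\dagger$ is nonzero and has the sign of $\log f$. It follows that $\dot K$ is a real closed ungrounded $H$-field with constant field $C$.

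\begin{definition}\label{def:closed}
The shift field $K$ is \textbf{closed} if it satisfies the following two conditions.
\begin{enumerate}
\item[(S4)] $\dot K$ is $\omega$-free and newtonian.
\item[(S5)] Let $m\in K^\times$, let $\Phi$ be a restricted analytic function on $[-1,1]^k$, and let
\[
P(Y)\ =\ b_0+B_0(Y)+c\,\Phi\big(b_1+B_1(Y),\ldots,b_k+B_k(Y)\big),
\]
where $c,b_j\in K$ and $B_j\in K[\sigma]$, and where $|b_j|\leq1/2$ and $B_j(m\oo)\subseteq\oo$ for $j\geq1$. Let $A\in K[\sigma]$ be nonzero of order at most $r$, let $t$ be a scale, and put $\epsilon\coloneqq t^{-2r-1}$. If
\[
P(0)\preceq\epsilon\|A\circ m\|_t\qquad\text{and}\qquad P(y+h)-P(y)-A(h)\preceq\epsilon\|A\circ h\|_t\quad\text{for all }y,h\prec m,
\]
then $P(y)=0$ for some $y\prec m$.
\end{enumerate}
\end{definition}

\noindent
These conditions are first-order and do not depend on the choice of $x$. If $K$ is closed, then $\Delta K=K$: for $b\neq0$, apply (S5) with $P=\Delta Y-b$, $A=\Delta$, $t=x$, and $m=bx^3$.

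\subsection{Subfields and embeddings}
An $\cL_{\an}$-substructure $F\subseteq K$ is \textbf{admissible} if it contains $x$, is closed under $\log$, $\sigma$, and $\sigma^{-1}$, and satisfies $\cO_F=C_F+\oo_F$, where $C_F\coloneqq C\cap F$. The image $\dot F$ of $F\cap\dot\cO$ is then a real closed ungrounded $H$-subfield of $\dot K$. We call $F$ \textbf{good} if in addition $\dot F$ is $\omega$-free. By Fact~\ref{fact:ADH}(1), increasing unions of good subfields are good, and cofinal admissible subfields of a closed shift field are good.

\medskip\noindent
An \textbf{embedding} of an admissible subfield into a shift field $L$ is a valued $\cL_{\an}$-embedding which respects $\log$ and $\sigma$. We take the image of $x$ as the distinguished element of $L$.

\begin{lemma}\label{lem:close}
Let $E\ni x$ be an $\cL_{\an}$-substructure of $K$ with $\sigma E\subseteq E$ and $\cO_E=C_E+\oo_E$. Let $\jmath\colon E\to L$ be a valued $\cL_{\an}$-embedding which commutes with $\sigma$. Suppose that for each $f\in E^>$ there is $g\in E$ with $f\sim g$, $\log g\in E$, and $\jmath(\log g)=\log\jmath(g)$. Then $\bigcup_n\sigma^{-n}E$ is admissible, and $\jmath$ extends to an embedding of it.
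\end{lemma}
\begin{proof}
The logarithm of $f/g$ is given by a restricted analytic function, so $E$ is closed under $\log$ and $\jmath$ respects $\log$. On $\sigma^{-n}E$, use $\sigma^{-n}\jmath\,\sigma^n$.
\end{proof}

\section{Transseries}\label{sec:T}
\noindent
For the construction of $\T$ and its composition, see~\cite{DMM01} or~\cite[Appendix A]{ADH17}. Right composition with any $g>\R$ is an automorphism of $\T_{\anexp}$ which respects infinite sums. Each $g>\R$ has an \textbf{exponentiality}, the integer $n$ with $\log_k\circ\, g\circ\exp_k\sim\exp_nx$ for all large $k$. Exponentiality is additive under composition, and $f\prec g$ if $f>\R$ has smaller exponentiality than $g$. This gives (S3) for the shift. Axiom (S1) is an instance of the monotonicity of composition~\cite{Ma26}. It follows that $C=\R$, and (S2) is then clear. So $(\T_{\anexp},\sigma)$ is a shift field.

\begin{lemma}\label{lem:hahn}
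Each finite subset of $\T$ lies in a Hahn field $\R[[\fM]]\subseteq\T$ such that $\sigma\R[[\fM]]=\R[[\fM]]$ and such that, for some iterated logarithm $\lambda$ of $x$, we have $\Delta\lambda\in\R[[\fM]]$ and $\fm\succ\lambda^n$ for all $n$ and all $\fm\succ1$ in $\fM$.
\end{lemma}
\begin{proof}
Let $l\geq1$ and $\ell\coloneqq\log_lx$. Put $\fM_0\coloneqq\ell^\R$, and let $\fM_{k+1}$ consist of all $\ell^ce^a$ with $c\in\R$ and $a\in\R[[\fM_k]]$ purely infinite. For suitable $k\geq l$, the field $\R[[\fM_k]]$ contains the given set. We show by induction on $k$ that
\[
\sigma^{\pm1}\R[[\fM_k]]\ \subseteq\ \R[[\fM_{\max(k,l)}]].
\]
It suffices to consider monomials. Induction on $j\leq l$ gives $\log_jx\sim\sigma^{\pm1}\log_jx\in\R[[\fM_l]]$, which settles the case $k=0$. Assume the claim for $k$ and let $a\in\R[[\fM_k]]$ be purely infinite. If $k<l$, then $a\prec x$, so $\sigma^{\pm1}a-a$ is an infinitesimal element of $\R[[\fM_l]]$, and $\sigma^{\pm1}e^a\in\R[[\fM_l]]$. If $k\geq l$, then $\sigma^{\pm1}e^a\in\exp\R[[\fM_k]]\subseteq\R[[\fM_{k+1}]]$. Now take $\fM\coloneqq\fM_k$ and $\lambda\coloneqq\log\ell$, noting that $\Delta\lambda=\log(\sigma\ell/\ell)$.
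\end{proof}

\noindent
The proof of (S5) below uses series whose coefficients are polynomials in one further logarithm. This device is familiar from the treatment of differential equations in~\cite{vdH06}.

\begin{proposition}\label{prop:T}
The shift field $(\T_{\anexp},\sigma)$ is closed.
\end{proposition}
\begin{proof}
The derivation $x\frac{d}{dx}$ preserves $\dot\cO$ and $\dot\oo$. If $f\not\asymp1$ is a unit of $\dot\cO$, then Taylor's formula~\cite{Ma26} gives $\Delta f-f'\preceq f''\preceq f/x^2$. Hence the derivation of $\dot\T$ is induced by $x\frac d{dx}$. The $H$-field $(\T,x\frac d{dx})$ is $\omega$-free and newtonian~\cite[Corollaries 11.7.15 and 15.0.2]{ADH17}, and its logarithmic sequence $(\log_nx)_{n\geq1}$ consists of units of $\dot\cO$. A pseudolimit in $\dot\T$ of the corresponding $\omega$-sequence would lift to a pseudolimit in $\T$, so $\dot\T$ is $\omega$-free. A quasilinear differential polynomial over $\dot\T$ lifts to a differential polynomial over $\dot\cO$. The lift is quasilinear over $\T$, since reduction commutes with compositional conjugation by units of $\dot\cO$. It has a zero in $\cO$, and the residue of this zero is a zero of the original polynomial. This proves (S4).

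For (S5), take $\fM$ and $\lambda$ as in Lemma~\ref{lem:hahn} with $x$ and all the data in $\R[[\fM]]$. Let $\cS\subseteq\T$ be the ring of sums $f=\sum_{\fm}p_\fm(\lambda)\fm$, where $\fm$ ranges over a well-based subset of $\fM$ and the $p_\fm$ are real polynomials. Let $\fd(f)$ be the largest $\fm$ with $p_\fm\neq0$, and let $\fd(0)\coloneqq0$. The ring $\cS$ is spherically complete with respect to $\fd$, and it is closed under $\sigma$ and $\theta_\lambda$. For $f\in\cS$, we have $f\prec1$ if and only if $\fd(f)\prec1$. Hence $P$ maps $\cS\cap m\oo$ into $\cS$, by Taylor expansion of $\Phi$ at a real point.

For $\fm\in\fM$, let $\alpha(\fm)\in\fM$ satisfy $\alpha(\fm)\asymp\|A\circ\fm\|_\lambda$. By Lemma~\ref{lem:norm}, $\alpha$ is an increasing bijection of $\fM$. For a real polynomial $p$, we have $\fd\big(\theta_\lambda^j(p(\lambda))-p^{(j)}(\lambda)\big)\prec1$. Therefore,
\[
A\big(p(\lambda)\fm\big)\ =\ (A_\fm p)(\lambda)\,\alpha(\fm)+(\text{terms with smaller monomials}),
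\]
where $A_\fm$ is a nonzero differential operator with real coefficients. Each $A_\fm$ is surjective on real polynomials. For nonzero $h\in\cS$, Lemma~\ref{lem:norm} gives $\|A\circ h\|_\lambda\asymp\lambda^n\alpha(\fd h)$ for some $n$, and $\epsilon\|A\circ h\|_t\preceq t^{-1}\|A\circ h\|_\lambda$. So for $y,h\in\cS\cap m\oo$ with $h\neq0$,
\[
\fd P(0)\prec\alpha(\fd m),\qquad\fd A(h)\preceq\alpha(\fd h),\qquad\fd\big(P(y+h)-P(y)-A(h)\big)\prec\alpha(\fd h).
\]
Suppose that $P$ has no zero in $\cS\cap m\oo$. Put $X_y\coloneqq\{z\in\cS:\fd(z-y)\preceq\alpha^{-1}(\fd P(y))\}$, so $X_0\subseteq m\oo$. If $y\in X_0$ and $z\in X_y$, then $\fd P(z)\preceq\fd P(y)$, so $X_z\subseteq X_y$. By the surjectivity of the $A_\fm$, some $z\in X_y$ satisfies $\fd P(z)\prec\fd P(y)$, and then $X_z\subsetneq X_y$. But by spherical completeness and Zorn's lemma, there is a minimal ball among the $X_y$ with $y\in X_0$. This is a contradiction.
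\end{proof}

\section{Immediate extensions}\label{sec:immediate}

\begin{assumption}
Until Corollary~\ref{cor:immediate}, $F$ is a good subfield of a closed shift field $M$, and $y\in M\setminus F$ is such that $v(y-F)$ has no largest element.
\end{assumption}

\noindent
The \textbf{nest} of $y$ is the intersection in $M$ of all balls over $F$ which contain $y$. It is disjoint from $F$. Put
\[
\cW\coloneqq\{m\in F^>:y-a\prec m\text{ for some }a\in F\},\qquad\Sigma\coloneqq\{s\in F^>:s\succeq1\text{ and }s^{-1}\cW\subseteq\cW\}.
\]
Then $\cW$ is upward closed for $\preceq$ and has no $\prec$-minimal element, and the nest consists of the $z$ with $z-y\prec m$ for all $m\in\cW$. The set $\Sigma$ is closed under products, and it contains each $s'\in F^>$ with $1\preceq s'\preceq s\in\Sigma$.

\subsection{Boxes and the order of a nest}
For $z\in M$, put $J_nz\coloneqq(z,\sigma z,\ldots,\sigma^{n-1}z)$. A \textbf{frame} is a triple $\beta=(a,m,t)$ from $F$ such that $m>0$, $y-a\prec m$, and $t$ is a scale. A frame gives triangular affine coordinates $u^\beta=(u_0^\beta,\ldots,u^\beta_{n-1})$ on $M^n$:
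\[
u_j^\beta(z_0,\ldots,z_{n-1})\ \coloneqq\ \sum_{k\leq j}b_{jk}(z_k-\sigma^ka),\qquad\text{where}\quad\theta_t^j\circ m^{-1}=\sum_{k\leq j}b_{jk}\sigma^k.
\]
Thus, $u_j^\beta(J_nz)=\theta_t^j\big((z-a)/m\big)$. The \textbf{box} $Q_n^\beta\subseteq M^n$ is defined by $u^\beta\in\oo^n$, and $Z_n$ is the intersection of all these boxes. If $z$ is in the nest, then $J_nz\in Z_n$.

\medskip\noindent
Let $\beta'=(a',\mu m,t')$ be another frame with $\mu\preceq1$. Then $u_j^\beta$ is an affine function of $u^{\beta'}$. Its constant term is $\theta_t^j((a'-a)/m)\in\oo_F$, and its other coefficients are those of $\theta_t^j\circ\mu$ with respect to the powers of $\theta_{t'}$. We say that $\beta'$ is \textbf{finer} than $\beta$ if $\mu\prec1$ and $t'\preceq t$. In this case, all coefficients lie in $\oo_F$, so $u^{\beta'}\in\cO^n$ implies $u^\beta\in\oo^n$. Hence $Z_n$ is defined by the $\cL_{\an}(F)$-formulas $|u_j^\beta|<1$. If $t'$ is any scale in $\Sigma$, then we may take $\mu=(t')^{-2n}$, and the coefficients again lie in $\oo_F$ by Lemma~\ref{lem:norm}. So in this case, it is enough to use frames with scale $t'$.

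\begin{definition}
The \textbf{order} of the nest is the least $r$ such that $(J_ry,g)\in Z_{r+1}$ for some $g\in F\langle J_ry\rangle$, or $\infty$ if there is no such $r$.
\end{definition}

\noindent
From now on, $r$ denotes the order, so $r\geq1$.

\begin{lemma}\label{lem:type}
Let $n\leq r$ be finite.
\begin{enumerate}
\item $F\langle J_ny\rangle$ is an immediate extension of $F$. If $F$ is embedded in a shift field $L$ and $z\in L^n$ lies in all the corresponding boxes, then there is a valued $\cL_{\an}$-embedding $F\langle J_ny\rangle\to L$ over $F$ with $J_ny\mapsto z$.
\item Each $\cL_{\an}(F)$-formula which holds at $J_ny$ holds on some box $Q_n^\beta$.
\item Each $\cL_{\an}(F)$-definable function $M^n\to M$ agrees on $Q_n^\beta$ with an $F$-series in $u^\beta$, for all sufficiently fine $\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume (1) for some $n<r$. The fibers of the boxes $Q^\beta_{n+1}$ over $J_ny$ are balls over $F\langle J_ny\rangle$. They contain $\sigma^ny$ and have no common point in $F\langle J_ny\rangle$, so Fact~\ref{fact:an}(2) gives (1) for $n+1$. Part (2) follows from (1) by compactness.

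For (3), let $E$ be the set of values $f(u^\beta(J_ny))$, where $f$ is an $F$-series and $\beta$ is a frame. This is a subring of $F\langle J_ny\rangle$ containing $F$ and $J_ny$. By (2), it suffices to show that $E$ is an $\cL_{\an}$-substructure. Suppose that the value of $f$ is nonzero. By (1), there are $c\in F^\times$ and $\eta\in\oo_F$ with $|f/c-1|<\eta$ at $J_ny$. After refining $\beta$, this inequality holds on $Q_n^\beta$, so $\|f/c-1\|\prec1$ by Lemma~\ref{lem:series}. Hence $f=c(1+\Phi(b,u^\beta))$, where $\Phi$ has no constant term. Inverses and roots of this value therefore lie in $E$. If the value lies in $[-1,1]$, then $c\in\R+(F\cap\ii)$, so $f$ is a real number plus a series in $(b,u^\beta)$ without constant term, after enlarging $b$. Such functions can be substituted into restricted analytic functions.
\end{proof}

\noindent
Suppose that $r<\infty$. We fix an $\cL_{\an}(F)$-definable function $G$ with $(J_ry,G(J_ry))\in Z_{r+1}$. By Lemma~\ref{lem:type}, for every $\beta$ the graph of $G$ over some box lies in $Q_{r+1}^\beta$. In particular, the graph of $G$ over $Z_r$ lies in $Z_{r+1}$. The next three subsections prove the following.

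\begin{proposition}\label{prop:solve}
If $r<\infty$, then the nest contains an element $z$ with $\sigma^rz=G(J_rz)$.
\end{proposition}

\subsection{The case $x\in\Sigma$}
We use frames $\beta=(a,m,x)$. The box $Q_n^\beta$ is then given by $z_j-\sigma^ja\prec\sigma^jm$ for $j<n$. By Lemma~\ref{lem:type}, we can choose $\beta$ so that on $Q_r^\beta$ the function $G$ is an $F$-series in $u^\beta$ and $\partial_jG\asymp c_j$ for certain $c_j\in F$, possibly zero. Then $\|\partial_jG\|\preceq c_j$. Put $\epsilon\coloneqq x^{-2r-1}$ and
\[
P(Y)\coloneqq\sigma^r(y+Y)-G\big(J_r(y+Y)\big),\qquad A\coloneqq\sigma^r-\sum_{j<r}\partial_jG(J_ry)\sigma^j.
\]
We have $\|A\circ h\|_x\asymp\max\big(|\sigma^rh|,\max_j|c_j\sigma^jh|\big)$. If $Y\prec\epsilon m$, then in the coordinates $u^\beta$, the point $J_r(y+Y)$ lies in the cube of radius $\epsilon$ around $J_ry$. On this cube, $\partial_jG$ varies by $\preceq\epsilon c_j$. The mean value theorem now gives
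\[
P(Y+h)-P(Y)-A(h)\ \preceq\ \epsilon\|A\circ h\|_x\qquad\text{for }Y,h\prec\epsilon m.
\]
We may assume that $P(0)\neq0$. Both $J_{r+1}y$ and $(J_ry,G(J_ry))$ lie in $Z_{r+1}$, so $P(0)\prec\sigma^rm'$ for all $m'\in\cW$. Since $\epsilon^{-1}\in\Sigma$, the element $m^*\coloneqq\epsilon^{-1}\sigma^{-r}(P(0))$ is $\prec m'$ for all $m'\in\cW$. Moreover, $P(0)\preceq\epsilon\|A\circ m^*\|_x$. By (S5), $P$ has a zero $Y\prec m^*$, and $z\coloneqq y+Y$ is as required.

\subsection{Newton's method}
From now on, suppose that $x\notin\Sigma$. We only consider frames $\beta=(a,m,t)$ for which $G$ is an $F$-series on $Q_r^\beta$. The graph of $G$ over $Q_r^\beta$ has an equation $u^\beta_r=g(u^\beta_0,\ldots,u^\beta_{r-1})$ for an $F$-series $g=g^\beta$. For $U\prec1$, the element $a+mU$ solves our equation if and only if $U$ is a zero of
\[
R(U)\ \coloneqq\ \theta_t^r(U)-g\big(U,\theta_t(U),\ldots,\theta_t^{r-1}(U)\big).
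\]
Put $N\coloneqq16r+5$.

\begin{lemma}\label{lem:newton}
Let $s\in M^>$ with $t,\|g\|\preceq s$ and $s^4\preceq x$. Let $u\prec1$ and $0\neq\delta\preceq s^{-N}$, and suppose that $R(u)\preceq\delta s^{-N}$. Then $R$ has a zero in $u+\delta\oo$.
\end{lemma}
\begin{proof}
The element $S\coloneqq s^4$ is a scale, and $\theta_t=w\theta_S$ for $w\coloneqq\Delta S/\Delta t\prec S^2$. With $q\coloneqq S/t$, we have $\Delta S=\sigma(q)\Delta t+t\Delta q\geq q\Delta t$, so $w\succeq s^3$. Since $\log w\prec S$, we have $\sigma(w^j)\sim w^j$ and $\theta_S(w^j)\prec w^j$. Induction on $j$ gives $\theta_t^j\in w^j(\theta_S^j+\oo[\theta_S])$. Let
\[
A\ \coloneqq\ \theta_t^r-\sum_{j<r}\partial_jg\big(u,\ldots,\theta_t^{r-1}(u)\big)\theta_t^j.
\]
The coefficients in the sum are $\preceq s\prec w$, so $A\in w^r(\theta_S^r+\oo[\theta_S])$. By Lemma~\ref{lem:norm}(1), $\|\theta_S^j\circ h\|_S\preceq\|\theta_S^r\circ h\|_S$ for $j\leq r$. Hence
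\[
\theta_t^j(h)\ \preceq\ \|\theta_t^j\circ h\|_S\ \preceq\ w^r\|\theta_S^r\circ h\|_S\ \asymp\ \|A\circ h\|_S\qquad(j\leq r,\ h\in M).
\]
If $h\prec\delta$, then also $\theta_t^j(h)\preceq\|\theta_t^j\circ s^{-N}\|_S\preceq s^{8r-N}$. The second partial derivatives of $g$ are $\preceq s$. So for $Y,h\prec\delta$,
\[
R(u+Y+h)-R(u+Y)-A(h)\ \preceq\ s^{1+8r-N}\|A\circ h\|_S\ =\ S^{-2r-1}\|A\circ h\|_S.
\]
Finally, $R(u)\preceq\delta s^{-N}\preceq S^{-2r-1}\|A\circ\delta\|_S$. Now apply (S5) to $R(u+Y)$ with the scale $S$.
\end{proof}

\begin{lemma}\label{lem:stab}
If there are $\beta=(a,m,t)$ and $s\in\Sigma$ with $t,\|g^\beta\|\preceq s$, then Proposition~\ref{prop:solve} holds.
\end{lemma}
\begin{proof}
We have $s^4\prec x$, as $x\notin\Sigma$. Put $u\coloneqq(y-a)/m$ and assume that $R(u)\neq0$. Let $\beta'=(a',\mu m,t)$ be a frame with $\mu\prec1$. The points $J_{r+1}y$ and $(J_ry,G(J_ry))$ lie in $Q^{\beta'}_{r+1}$, and their coordinates $u_r^{\beta'}$ differ by $R(u)/\sigma^r\mu$. Hence $R(u)\prec\sigma^r\mu\preceq\mu$. Since $s\in\Sigma$, the element $\delta\coloneqq s^NR(u)$ satisfies $\delta m\prec m'$ for all $m'\in\cW$. In particular, $\delta\prec s^{-N}$. Lemma~\ref{lem:newton} gives a zero $U\in u+\delta\oo$ of $R$, and $a+mU$ lies in the nest.
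\end{proof}

\begin{lemma}
If $\log x\in\Sigma$, then the hypothesis of Lemma~\ref{lem:stab} holds.
\end{lemma}
\begin{proof}
We use frames with scale $t\coloneqq\log x$. Choose $\beta=(a,m,t)$ with $m/x\notin\cW$. If $\beta'=(a',\mu m,t)$ is finer, then $1/x\prec\mu\prec1$, so conjugation by $\mu$ preserves $\cO[\theta_t]$ by Lemma~\ref{lem:norm}(4). Hence $u^\beta$ differs by a constant from $\mu Vu^{\beta'}$, for a triangular matrix $V\in\mathrm{GL}_{r+1}(\cO_F)$. In particular, in the coordinates $u^\beta$, the box $Q_n^{\beta'}$ is the cube of radius $\mu$ around $J_ny$.

Take $s\in F^>$ with $s\asymp\max(1,|\partial_0g|,\ldots,|\partial_{r-1}g|)$ at $J_ry$. We claim that $s\in\Sigma$. We may assume that $s\asymp\partial_jg$ at $J_ry$ for some $j$. Given $\mu$ as above, there is $\nu\prec1$ with $\nu m\in\cW$ such that, on the cube of radius $\nu$ around $J_ry$, we have $\partial_jg\asymp s$ and $g$ varies by $\prec\mu$. By the mean value theorem, $sh\prec\mu$ for all $h\prec\nu$. So $\mu m/s\succeq\nu m$, which proves the claim.

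Now choose $\beta'$ so that all $\partial_jg$ are $\preceq s$ on $Q_r^{\beta'}$. On this box, $g$ varies by $\preceq s\mu$, so $g^{\beta'}$ varies by $\preceq s$. As $g^{\beta'}\prec1$ at $J_ry$, we get $\|g^{\beta'}\|\preceq s$. Thus, $\beta'$ and $s\log x$ are as required.
\end{proof}

\subsection{The case $\log x\notin\Sigma$}\label{subsec:slow}
Choose $\beta=(a,m,t)$ with $t\preceq\log x$ and $m/\log x\notin\cW$, and put
\[
I\ \coloneqq\ \{\mu\in F^>:\mu\prec1\text{ and }\mu m\in\cW\}.
\]
Each $\mu\in I$ is $\succ1/\log x$. We keep $m$ fixed. We may still replace $a$ by a better approximation of $y$, or $t$ by a scale $t'\prec t$. Then $G$ remains an $F$-series on the box, since $\theta_t^j\in\oo[\theta_{t'}]$ for $j\geq1$.

Let $\beta'=(a',\mu m,t')$ be finer than $\beta$, and let $S$ be a scale with $t,\mu^{-1}\preceq S$. By Lemma~\ref{lem:norm},
\[
\|\theta_{t'}^j\circ\mu^{-1}\|_t\ \preceq\ \|\theta_{t'}^j\circ\mu^{-1}\|_S\ \preceq\ S^{2r+1}\qquad(j\leq r).
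\]
Therefore, in the coordinates $u^\beta$ and for $n\leq r+1$,
\begin{equation}\label{eq:cube}
Q_n^{\beta'}\text{ contains the cube of radius }S^{-2r-1}\text{ around each of its points.}
\end{equation}

Suppose first that $I$ is closed under squaring. Then $\mu^{-1}\in\Sigma$ for all $\mu\in I$, and we can arrange that $t\in\Sigma$. Take $\beta'$ with $g\prec1$ on $Q_r^{\beta'}$, and put $S\coloneqq\max(t,\mu^{-1})\in\Sigma$. By~\eqref{eq:cube} and Lemma~\ref{lem:series}, $\|g\|\preceq S^d$ for some $d\geq1$, so Lemma~\ref{lem:stab} applies.

\medskip\noindent
It remains to treat the case that there is $\epsilon\in I$ with $\epsilon^2\notin I$. Arrange that $t\preceq\epsilon^{-1}$ and $y-a\prec\epsilon m$, and write $\theta\coloneqq\theta_t$. Now $S\coloneqq\epsilon^{-2}$ works in~\eqref{eq:cube} for every $\beta'$. So for $n\leq r+1$, the set $Z_n$ contains the cube of radius $S^{-2r-1}$ around each of its points. As $g\prec1$ on $Z_r$, we have $\|g\|\preceq s\coloneqq S^d$ for some $d\geq1$. Put $\delta\coloneqq s^{-N}$. The elements $\epsilon$, $s$, and $\delta$ are units of $\dot\cO$.

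For $0<\eta\prec1$, we have $\theta(\eta)=(\sigma\eta^{1/2}+\eta^{1/2})\theta(\eta^{1/2})$, so $\|\theta\circ\eta\|_t\preceq\eta^{1/2}$. Hence $\|\theta^j\circ\epsilon\|_t\preceq\epsilon^{1/2^j}$. Comparing $\beta$ with the frame $(a,\epsilon m,t)$, we see that $u_j^\beta\preceq\epsilon^{1/2^r}$ on $Z_r$. By Taylor's formula, a Taylor polynomial $p\in F[U_0,\ldots,U_{r-1}]$ of $g$ of large enough degree satisfies
\[
g-p\ \prec\ \delta^2\quad\text{on }Z_r.
\]
The coefficients of $p$ are $\preceq s$, so they lie in $\dot\cO$. Let $\bar u=(u_0,\ldots,u_{r-1})\coloneqq u^\beta(J_ry)$ and $u_r\coloneqq p(\bar u)$. Since $\delta^2\preceq S^{-2r-1}$, the point with coordinates $(u_0,\ldots,u_r)$ lies in $Z_{r+1}$.

\begin{lemma}\label{lem:residue}
The elements $\dot u_0,\ldots,\dot u_{r-1}$ are algebraically independent over $\dot F$. Equip the ordered valued subfield $\kk\coloneqq\dot F(\dot u_0,\ldots,\dot u_{r-1})$ of $\dot M$ with the derivation $\partial$ which is induced by $\theta$ on $\dot F$ and satisfies $\partial\dot u_j=\dot u_{j+1}$ for $j<r$. Then $\kk$ is an immediate differentially algebraic $H$-field extension of $\dot F$.
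\end{lemma}
\begin{proof}
Let $q$ be a polynomial over $F\cap\dot\cO$ with $q(\bar u)\in\dot\oo$. By Lemma~\ref{lem:type}, there is $\eta\in F\cap\dot\oo$ with $|q|\leq\eta$ on $Z_r$. By Lemma~\ref{lem:series}, $\|q\|\preceq\eta S^k$ for some $k$, so all coefficients of $q$ lie in $\dot\oo$. This proves algebraic independence. The extension is immediate because $F\langle J_ry\rangle$ is immediate over $F$.

Let $\beta'=(a',\mu m,t')$ be finer than $\beta$. Let $u_0',\ldots,u_r'\in\oo$ be the $\beta'$-coordinates of the point with $\beta$-coordinates $(u_0,\ldots,u_r)$, and let $\partial'$ be the multiple of $\partial$ which is induced by $\theta_{t'}$ on $\dot F$. The elements $\mu^{-1}$, $(a-a')/(\mu m)$, and $\Delta t/\Delta t'$ lie in $\dot\cO$, and reduction $(F\cap\dot\cO)[\theta]\to\dot F[\partial]$ is a ring morphism. Hence $\dot u_j'=(\partial')^j\dot u_0'$ for $j\leq r$.

Let $f\in\kk$ with $f\prec1$. Then $f$ is the residue of $q_1(\bar u)/q_2(\bar u)$, for polynomials $q_1,q_2$ over $F$ with $q_1(\bar u)\prec1$ and $q_2(\bar u)\sim1$. By Lemmas~\ref{lem:type} and~\ref{lem:series}, for all sufficiently fine $\beta'$, the polynomials $q_1$ and $q_2-1$ have coefficients in $\oo_F$ when written in the coordinates $u^{\beta'}$. The derivation $\partial'$ sends the residues of these coefficients, as well as $\dot u_0',\ldots,\dot u_{r-1}'$, to elements $\prec1$. Thus, $\partial'f\prec1$, that is, $\partial f\prec\partial\dot t'$. As $t'$ can be taken arbitrarily small and $F$ is closed under $\log$, we get $\partial f\prec h^\dagger$ for all $h\succ1$ in $\dot F$.

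Every element $\succ1$ of $\kk$ has the form $h(1+f)$ with $h$ and $f$ as above, so its logarithmic derivative is $\sim h^\dagger>0$. It follows that $\kk$ is an $H$-field with the same constants as $\dot F$.
\end{proof}

\noindent
By Fact~\ref{fact:ADH}(3) and (S4), $\kk$ embeds over $\dot F$ into $\dot M$, with the derivation induced by $\theta$. Lift the image of $\dot u_0$ to $u^*\in\dot\cO$. For each finer frame $(a',\mu m,t')$, the residue of $(a+mu^*-a')/(\mu m)$ is the image of $\dot u_0'\prec1$. So $a+mu^*$ lies in the nest. Moreover,
\[
\theta^r(u^*)-p\big(u^*,\ldots,\theta^{r-1}(u^*)\big)\ \in\ \dot\oo,
\]
and hence $R(u^*)\preceq\delta^2=\delta s^{-N}$. Lemma~\ref{lem:newton} gives a zero $U\in u^*+\delta\oo$ of $R$. Since $\delta\prec\mu$ for all $\mu\in I$, the element $a+mU$ lies in the nest. This completes the proof of Proposition~\ref{prop:solve}.

\subsection{Extending embeddings}

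\begin{corollary}\label{cor:immediate}
Let $K$ and $L$ be closed shift fields, where $L$ is $|K|^+$-saturated. Let $F\subseteq K$ be good, let $\imath\colon F\to L$ be an embedding, and let $y\in K\setminus F$ be such that $v(y-F)$ has no largest element. Then $\imath$ extends to an embedding of an admissible subfield of $K$ which is a proper immediate extension of $F$. If the nest of $y$ has infinite order, then this subfield can be taken to contain $y$, and $y$ can be sent to any $\tilde y\in L$ in the corresponding nest.
\end{corollary}
\begin{proof}
By saturation, the corresponding nest in $L$ contains some $\tilde y$. If the order is infinite, then Lemma~\ref{lem:type} gives a valued $\cL_{\an}$-embedding of the immediate extension $F\langle y,\sigma y,\ldots\rangle$ with $\sigma^ny\mapsto\sigma^n\tilde y$. If the order is $r<\infty$, then by the same lemma, the nest of $\tilde y$ over $\imath(F)$ has order $r$, with the function $\imath(G)$. Proposition~\ref{prop:solve} gives solutions $z\in K$ and $\tilde z\in L$ in the two nests. The immediate extension $F\langle J_rz\rangle$ is closed under $\sigma$, and its embedding with $J_rz\mapsto J_r\tilde z$ commutes with $\sigma$. In both cases, we finish by Lemma~\ref{lem:close}.
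\end{proof}

\section{Extensions which are not immediate}\label{sec:other}

\begin{assumption}
In this section, $K$ and $L$ are closed shift fields, $L$ is $|K|^+$-saturated, $F$ is a good subfield of $K$, and $\imath\colon F\to L$ is an embedding. We identify $F$ with $\imath(F)$ and write $C$ for the constant field of $K$.
\end{assumption}

\subsection{Adjoining slowly growing elements}

\begin{lemma}\label{lem:lambda}
No immediate differentially algebraic $H$-field extension $\kk$ of $\dot F$ contains an element $\zeta$ such that $\zeta-\dot b_\ell\prec\dot\ell$ for all scales $\ell\preceq\log x$ in $F$, where $b_\ell\coloneqq\log\Delta\ell$.
\end{lemma}
\begin{proof}
Suppose otherwise, and put $s\coloneqq(\zeta-\dot b_{\log x})'$. Let $g\in F\cap\dot\cO$ with $g>C$, and put $\ell\coloneqq\log g$. Then $\dot g^\dagger=\dot\ell'$ is the residue of $\Delta\ell/\Delta\log x$, so
\[
s-\dot g^{\dagger\dagger}\ =\ (\zeta-\dot b_\ell)'\ \prec\ \dot\ell'\ =\ \dot g^\dagger.
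\]
Each $h\succ1$ in $\kk$ is $\sim\pm\dot g$ for some such $g$. Then $h^\dagger\sim\dot g^\dagger$, so $h^{\dagger\dagger}-\dot g^{\dagger\dagger}\prec h^\dagger$, and hence $s-h^{\dagger\dagger}\prec h^\dagger$. This contradicts parts (2) and (3) of Fact~\ref{fact:ADH}.
\end{proof}

\begin{proposition}\label{prop:slow}
If $F$ is not cofinal in $K$, then $\imath$ extends to an embedding of a good subfield $E\supsetneq F$ with $C_E=C_F$.
\end{proposition}
\begin{proof}
Take $y\in K^>$ with $y\succ1$ and $y<f$ for all positive $f\succ1$ in $F$. By saturation, take $\tilde y\in L$ with the same properties. Put $z\coloneqq\log\Delta y$ and $\tilde z\coloneqq\log\Delta\tilde y$. By Lemma~\ref{lem:basic}(3), $z-b_\ell\prec\ell$ for all scales $\ell\in F$, and likewise for $\tilde z$. By Lemma~\ref{lem:lambda}, no element of $F$ satisfies all these conditions. So $v(z-F)$ has no largest element, $\tilde z$ lies in the corresponding nest, and for this nest we have $\cW=\{m\in F^>:m\succ1\}$.

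Suppose that the nest has finite order. We have $\log x\notin\Sigma$, and we are in the last case of Subsection~\ref{subsec:slow}, with $\epsilon=m^{-1/2}$. The field $\kk$ of Lemma~\ref{lem:residue} contains $\dot z$. After rescaling its derivation, this contradicts Lemma~\ref{lem:lambda}. So the order is infinite, and Corollary~\ref{cor:immediate} extends $\imath$ to an immediate admissible extension $F_1\ni z$ of $F$, with $z\mapsto\tilde z$.

Put $y_n\coloneqq\log_ny$. For $f\in F^>$ and rational $q,q_0,\ldots,q_n$, not all zero, the logarithm of $f(\Delta y)^q\prod_jy_j^{q_j}$ is
\[
(\log f+qz)+\textstyle\sum_jq_jy_{j+1}.
\]
If $q\neq0$ or $f\not\asymp1$, then the first summand is $\succeq\ell$ for some scale $\ell\in F$, so it dominates. Otherwise, the first nonzero term of the sum dominates. The same holds for $\tilde y$. By Fact~\ref{fact:an}(1), we get a valued $\cL_{\an}$-embedding of
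\[
E\ \coloneqq\ \textstyle\bigcup_nE_n,\qquad E_n\coloneqq F_1\langle\Delta y,y_0,\ldots,y_n\rangle,
\]
with $\Delta y\mapsto\Delta\tilde y$ and $y_n\mapsto\log_n\tilde y$, and $E$ has the same residue field as $F$. In the identities
\begin{gather*}
\sigma^{\pm1}\Delta y=\exp(\sigma^{\pm1}z-z)\Delta y,\qquad\sigma y=y+\Delta y,\qquad\sigma^{-1}y=y-\sigma^{-1}\Delta y,\\
\sigma^{\pm1}y_{n+1}=y_{n+1}+\log(\sigma^{\pm1}y_n/y_n),
\end{gather*}
$\exp$ is applied to an element of $\oo$ and $\log$ to an element of $1+\oo$. So $\sigma E_n=E_n$, and the embedding commutes with $\sigma$. By Lemma~\ref{lem:close}, $E$ is admissible and the embedding respects $\log$. Finally, $\log|f|\succeq y_{n+1}$ for all $f\in E_n^\times$ with $f\not\asymp1$. Hence each $\dot E_n$ is grounded, and $\dot E$ is $\omega$-free by Fact~\ref{fact:ADH}(1).
\end{proof}

\subsection{Constants and exponentials}
The next lemma is the analog of the constant field extensions in~\cite[Sections 4 and 6]{Ka22}.

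\begin{lemma}\label{lem:constants}
Let $\jmath\colon C\to C_L$ be an embedding of models of $T_{\anexp}$ which agrees with $\imath$ on $C_F$. Then $F\langle C\rangle$ is admissible, and it has an embedding into $L$ which extends both $\imath$ and $\jmath$.
\end{lemma}
\begin{proof}
We adjoin constants one at a time. Suppose that $E\subseteq F\langle C\rangle$ has been embedded as a valued $\cL_{\an}$-structure, compatibly with $\imath$ and $\jmath$, and that $\Gamma_E=\Gamma_F$ and $\cO_E=C_E+\oo_E$. Let $c\in C\setminus E$. The cuts of $c$ and $\jmath(c)$ over $E$ are determined by their cuts over $C_E$, so we get an $\cL_{\an}$-embedding of $E\langle c\rangle$ with $c\mapsto\jmath(c)$. By Fact~\ref{fact:an}(3), $E\langle c\rangle$ has value group $\Gamma_F$ and valuation ring $C_E\langle c\rangle+\oo_{E\langle c\rangle}$. Thus, its elements $\preceq1$ are bounded by constants and its elements $\prec1$ are bounded by elements of $\oo_F$, so the embedding respects the valuation. The resulting embedding of $F\langle C\rangle$ commutes with $\sigma$, as it does so on generators. Each positive element of $F\langle C\rangle$ is $\sim cf$ for some $c\in C^>$ and $f\in F^>$, so Lemma~\ref{lem:close} applies.
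\end{proof}

\noindent
Suppose that $F$ is cofinal in $K$ and contains $C$. Then $f\in K$ is $\preceq1$ if and only if $|f|\leq c$ for some $c\in C$, and $f\succ1$ if and only if $|f|>g$ for some positive $g\succ1$ in $F$. So every ordered field embedding which extends $\imath$ respects the valuation.

\begin{lemma}\label{lem:exp}
If $F$ is cofinal in $K$ and contains $C$, then $\imath$ extends to an embedding of an admissible subfield which is closed under $\exp$.
\end{lemma}
\begin{proof}
Let $E$ be the closure of $F$ under $\exp$, $\log$, and the functions of $\cL_{\an}$, so $\sigma E=E$. Extend $\imath$ to $E$ by Fact~\ref{fact:exp}. The maps $\imath\sigma$ and $\sigma\imath$ agree on $F$ and respect all these functions, so they agree on $E$.
\end{proof}

\subsection{Nested extensions}
In this subsection, we prove the following.

\begin{proposition}\label{prop:nested}
Suppose that $F\neq K$ is cofinal in $K$, contains $C$, and is closed under $\exp$. Suppose also that $v(z-F)$ has a largest element for every $z\in K\setminus F$. Then $\imath$ extends to an embedding of a strictly larger admissible subfield.
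\end{proposition}

\noindent
Call $w\in K^>$ \textbf{new} if $vw\notin\Gamma_F$. Since $C\subseteq F$, the largest element of $v(z-F)$ is not in $\Gamma_F$ for $z\in K\setminus F$. If $w$ is new, then $\log w\notin F+\cO$, because $F$ is closed under $\exp$. Hence we can write
\[
\log w\ =\ a\pm w^*,\qquad a\in F,\quad w^*\text{ new},\quad w^*\succ1.
\]
Then $w^*\preceq\log w-b$ for all $b\in F$. We say that $\tilde w\in L$ \textbf{matches} the new element $w$ if the two realize the same cut over $F$. By cofinality, we then have $\tilde w\prec f$ whenever $w\prec f\in F$, and $\tilde w\succ f$ whenever $w\succ f\in F$. Matching is preserved by three operations.
\begin{itemize}
\item For $j\in\Z$, the element $\sigma^jw$ is new and is matched by $\sigma^j\tilde w$.
\item The element $\tilde w^*\coloneqq\pm(\log\tilde w-a)$ matches $w^*$, as $F$ is closed under $\exp$. In particular, $\tilde w^*\preceq\log\tilde w-b$ for all $b\in F$.
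\item If $w\succ1$, then $\Delta w$ is new and is matched by $\Delta\tilde w$.
\end{itemize}
To see the third, let $b\in F^>$ and take $y\in K$ with $\Delta y=b$. If $y\preceq1$, take $f\in F^>$ with $1\prec f\prec w$. Then $b\prec\Delta f$, so $b\prec\Delta w$ and $b\prec\Delta\tilde w$. If $y\succ1$, then $y\asymp f$ for some $f\in F^>$ by Corollary~\ref{cor:sum}, so $b\asymp\Delta f$. We then compare $f$ with $w$ and with $\tilde w$ and use Lemma~\ref{lem:basic}(1).

\begin{lemma}\label{lem:indep}
Let $w_i\in K^>$ and $\tilde w_i\in L^>$ satisfy $\log w_i=a_i\pm\mu_i$ and $\log\tilde w_i=a_i\pm\tilde\mu_i$, with the same signs and the same $a_i\in F$. Suppose that each $\mu_i\succ1$ is new and is matched by $\tilde\mu_i$, that the values $v\mu_i$ are distinct, and that $\mu_i\prec\mu_j$ implies $\tilde\mu_i\prec\tilde\mu_j$. Then the $vw_i$ are $\Q$-linearly independent over $\Gamma_F$, and $\imath$ extends to a valued $\cL_{\an}$-embedding with $w_i\mapsto\tilde w_i$.
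\end{lemma}
\begin{proof}
The logarithm of a nontrivial product $f\prod_iw_i^{q_i}$ with $f\in F^>$ has the form $b+\sum_i\pm q_i\mu_i$ with $b\in F$. The nonzero summands have distinct values, so the logarithm is $\succ1$ and has the sign of the dominant summand. The corresponding summand dominates in $L$. Now use Fact~\ref{fact:an}(1).
\end{proof}

\noindent
Take a new element $m_0\succ1$ and, by saturation, a matching $\tilde m_0\in L$. Put $m_{n+1}\coloneqq m_n^*$ and $\tilde m_{n+1}\coloneqq\tilde m_n^*$. Then $m_{n+1}\preceq\log m_n$. So either $m_n\succ\exp_kx$ for all $n$ and $k$, or $m_n\prec x$ for all large $n$.

\begin{proof}[Proof of Proposition~\ref{prop:nested} when $m_n\succ\exp_kx$ for all $n,k$]
We have $\Delta\log m_n\succ1$, so $\sigma m_n\succ m_n$. Applying (S3) to $\frac12\log m_n$, we get $\sigma^km_{n+1}\preceq m_n^{1/2}\prec m_n$ for all $k\in\N$. Hence the elements $\sigma^jm_n$, for $j\in\Z$ and $n\in\N$, have distinct values, and the $\sigma^j\tilde m_n$ are ordered by $\prec$ in the same way. Since $\log\sigma^jm_n\in F\pm\sigma^jm_{n+1}$, Lemmas~\ref{lem:indep} and~\ref{lem:close} apply to $F\langle\sigma^jm_n:j\in\Z,n\in\N\rangle$.
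\end{proof}

\noindent
For the rest of this subsection, we assume that $m_0\prec x$, after discarding finitely many terms. If $\log m_n\asymp m_{n+1}$ for all large $n$, then we say that we are in the \textbf{atomic case}. In that case, after discarding more terms, we have $\log_nm_0\sim m_n$ for all $n$, so we may and do take $m_n=\log_nm_0$.

\medskip\noindent
Fix $k\in\N$. Define new elements $w_n$ and $\mu_n\coloneqq w_n^*$, with $\log w_n=a_n\pm\mu_n$, by
\[
w_n\coloneqq m_n\quad(n\leq k),\qquad w_{n+1}\coloneqq\Delta\mu_n\quad(n\geq k).
\]
The same recursion defines matching elements $\tilde w_n,\tilde\mu_n\in L$. We have $\mu_{n+1}\preceq\log\mu_n\prec\mu_n$. This is clear for $n<k$. For $n\geq k$, take a scale $\ell\in F$ with $\ell\prec\mu_n$ and note that $\mu_{n+1}\preceq\log\Delta\mu_n-\log\Delta\ell\preceq\log\mu_n$ by Lemma~\ref{lem:basic}(3). The same argument works in $L$, so Lemma~\ref{lem:indep} embeds
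\[
D_k\ \coloneqq\ \textstyle\bigcup_nE_n,\qquad E_n\coloneqq F\langle w_0,\ldots,w_n\rangle.
\]
We have $\Delta\mu_n\prec1$ and
\begin{equation}\label{eq:shiftw}
\sigma w_n\ =\ w_n\exp(\Delta a_n)\exp(\pm\Delta\mu_n),
\end{equation}
where $\Delta\mu_n=w_{n+1}$ for $n\geq k$ and $\Delta\mu_n=\sigma w_{n+1}-w_{n+1}$ for $n<k$. It follows that $\sigma E_n\subseteq E_{n+1}$ for $n\geq k$, that the embedding commutes with $\sigma$, and that $D_k$ is generated over $F$ by the $\sigma^jm_n$ with $j\geq0$ and $n\leq k$. So these embeddings combine to an $\cL_{\an}$-embedding $\jmath$ of $D\coloneqq\bigcup_kD_k$ which commutes with $\sigma$. By~\eqref{eq:shiftw}, $\bigcup_n\sigma^{-n}D$ has the same value group as $D$.

It remains to deal with logarithms. The subfield $H\coloneqq F\langle m_0,m_1,\ldots\rangle$ of $D$ is closed under $\log$, and $\jmath$ respects $\log$ on $H$.

\begin{proof}[Proof of Proposition~\ref{prop:nested} when $m_0\prec x$, outside of the atomic case]
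We have $\Delta m_n\asymp m_n\Delta\log m_n$. Each $\log m_n$ is $\asymp m_{n+1}$ or $\asymp$ an element of $F$, and the latter happens for infinitely many $n$. Hence $v(\Delta m_n)\in\Gamma_H$ for all $n$. If $h\in H$ is a scale, then $\log h$ is $\asymp$ an element of $F$ or some $m_n$, so $v(\Delta h)=v(h\Delta\log h)\in\Gamma_H$. Now if $vw_n\in\Gamma_H$, then $\log w_n\in H+\cO$, so $v\mu_n\in\Gamma_H$, and so $vw_{n+1}\in\Gamma_H$. Thus, $D$ is an immediate extension of $H$, and Lemma~\ref{lem:close} applies to $D$.
\end{proof}

\noindent
In the atomic case, we adjoin one more logarithm, namely $z\coloneqq\log\Delta m_0$. We first show that $D$ does not approximate $z$ too well. A problem of the same kind is central in~\cite{Ka26}.

\begin{lemma}\label{lem:noapprox}
In the atomic case, $\Gamma_D=\Gamma_H+\Q v(\Delta m_0)$ and $z\notin D+\cO$.
\end{lemma}
\begin{proof}
We have $\Delta m_n\sim m_n\Delta m_{n+1}$ for all $n$. Taking a scale $\ell\prec m_{n+1}$ in $F$, we get $\log\Delta m_n-\log\Delta\ell\sim m_{n+1}$ from Lemma~\ref{lem:basic}(3). Hence $w^*\asymp m_{n+1}$ for every positive $w\asymp\Delta m_n$. For each $k$, induction now gives $w_n\asymp\Delta m_n$ for $n>k$. This proves the first assertion.

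Suppose that $z\in D_k+\cO$. We have $z-\sum_{n\leq k+1}\log w_n\prec1$, and $\log w_n\in E_k$ for $n<k$. So there is a least $n\geq k$ for which some $g\in E_n$ satisfies
\[
e\ \coloneqq\ g-\mu_k\mp\mu_{k+1}\ \preceq\ 1.
\]
Then $\Delta e=\Delta g-w_{k+1}\mp w_{k+2}$, and $\Delta e\prec\Delta\mu_j=w_{j+1}$ for all $j\geq k$. If $n=k$, then $\Delta e\in E_{k+1}\mp w_{k+2}$, so $\Delta e\succeq w_{k+2}$, a contradiction. Hence $n>k$.

The extension $E_{n-1}\langle g\rangle=E_n$ of $E_{n-1}$ is not immediate. By Fact~\ref{fact:an}(2), we have $g=g_0+h$ with $g_0\in E_{n-1}$ and $vh\notin\Gamma_{E_{n-1}}$, and the minimality of $n$ gives $h\succ1$. Write $h=\Psi(w_n)$, where $\Psi$ is $\cL_{\an}(E_{n-1})$-definable. By parts (1) and (4) of Fact~\ref{fact:an}, $\Psi$ is differentiable with $\Psi'(\xi)\asymp h/w_n$ at every $\xi\sim w_n$. Let $\Psi_1$ be obtained from $\Psi$ by applying $\sigma$ to its parameters, so $\Psi_1$ is $\cL_{\an}(E_n)$-definable. By~\eqref{eq:shiftw}, $\sigma w_n=b\exp(\pm w_{n+1})$ with $b\in E_n$. The mean value theorem gives
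\[
\sigma h-\Psi_1(b)\ \asymp\ \frac{\sigma h}{\sigma w_n}(\sigma w_n-b)\ \asymp\ \sigma(h)w_{n+1}.
\]
In particular, $\sigma h\sim\Psi_1(b)\in E_n$, so $v(\sigma(h)w_{n+1})\notin\Gamma_{E_n}$. As $\sigma g_0\in E_n$ and $\sigma h\succ1$, we see that $\Delta e$ is the sum of an element of $E_n$ and an element $\asymp\sigma(h)w_{n+1}$. (If $n=k+1$, then the term $w_{k+2}$ is absorbed by the second summand.) Hence $\Delta e\succeq\sigma(h)w_{n+1}\succ w_{n+1}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nested} in the atomic case]
Put $\tilde z\coloneqq\log\Delta\tilde m_0$. Since $\sigma\Delta m_0\sim\Delta m_0$, we have $\Delta z\in D$ and $\jmath(\Delta z)=\Delta\tilde z$. Let $g\in D$. By Lemma~\ref{lem:noapprox}, $z-g\succ\ell$ for some scale $\ell\in F$. So $\Delta(z-g)\in D$ is $\succ\Delta\ell$ and has the sign of $z-g$. Applying $\jmath$, we get $\Delta(\tilde z-\jmath g)\succ\Delta\ell$. Hence $\tilde z-\jmath g\succ1$, and this element has the same sign as $z-g$ by (S1). Therefore, $\jmath$ extends to an $\cL_{\an}$-embedding of $D\langle z\rangle$ with $z\mapsto\tilde z$, and this embedding commutes with $\sigma$.

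By Corollary~\ref{cor:sum}, applied to $\bigcup_n\sigma^{-n}D$, we have $v(z-D)\subseteq\Gamma_D$. As $C\subseteq D$, this set has no largest element, so $D\langle z\rangle$ is immediate over $D$. By Lemma~\ref{lem:noapprox}, each positive element of $D\langle z\rangle$ is $\sim h(\Delta m_0)^q$ for some $h\in H^>$ and $q\in\Q$. Thus, Lemma~\ref{lem:close} applies to $D\langle z\rangle$.
\end{proof}

\section{Model completeness}\label{sec:mc}

\begin{proposition}\label{prop:embed}
Let $K$ and $L$ be closed shift fields, where $L$ is $|K|^+$-saturated. Let $F\subseteq K$ be good, let $\imath\colon F\to L$ be an embedding, and let $\jmath\colon C_K\to C_L$ be an embedding of models of $T_{\anexp}$ which agrees with $\imath$ on $C_F$. Then $\imath$ and $\jmath$ extend to a common embedding $K\to L$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:slow} and Zorn's lemma, we arrange that $F$ is cofinal in $K$, without changing $C_F$. From then on, every admissible subfield containing $F$ is good. By Lemma~\ref{lem:constants}, we arrange that $C_K\subseteq F$ and that $\imath$ extends $\jmath$. By Zorn's lemma, we arrange that $\imath$ does not extend to any larger admissible subfield. Then $F$ is closed under $\exp$ by Lemma~\ref{lem:exp}, and $v(z-F)$ has a largest element for every $z\in K\setminus F$ by Corollary~\ref{cor:immediate}. Proposition~\ref{prop:nested} now gives $F=K$.
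\end{proof}

\begin{theorem}\label{thm:main}
The theory of closed shift fields is complete and model complete. It is the theory of $(\T_{\anexp},\sigma)$.
\end{theorem}
\begin{proof}
Let $F\subseteq K$ be an extension of closed shift fields, and let $L$ be a $|K|^+$-saturated elementary extension of $F$. Choosing $x\in F$, we see that $F$ is a good subfield of $K$. As $T_{\anexp}$ is model complete, $C_K$ embeds into $C_L$ over $C_F$. By Proposition~\ref{prop:embed}, $K$ embeds into $L$ over $F$. Model completeness follows by Robinson's test.

For completeness, let $K$ and $L$ be closed, where $L$ is $|K|^+$-saturated, and put $F\coloneqq\R\langle x,\log x,\log_2x,\ldots\rangle\subseteq K$. By Fact~\ref{fact:an}(1), Lemma~\ref{lem:close}, and the identities
\[
\sigma^{\pm1}\log_{n+1}x\ =\ \log_{n+1}x+\log(\sigma^{\pm1}\log_nx/\log_nx),
\]
the subfield $F$ is admissible, has constant field $\R$, and embeds into $L$. It is good, since $\dot F$ is an increasing union of grounded $H$-fields. So $K$ embeds into $L$, and $K\equiv L$ by model completeness. The last assertion follows from Proposition~\ref{prop:T}.
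\end{proof}

\subsection{Definable sets}

\begin{corollary}\label{cor:definable}
Every subset of $\R^n$ which is definable with parameters in $(\T_{\anexp},\sigma)$ is definable in $\R_{\anexp}$. Every definable subset of $\T$ contains or is disjoint from some interval $(f,+\infty)$.
\end{corollary}
\begin{proof}
Let $K$ be an elementary extension of $(\T_{\anexp},\sigma)$, and let $L$ be a $|K|^+$-saturated elementary extension of $K$. Let $c,\tilde c\in C_K^n$ have the same type in the sense of $T_{\anexp}$. Some embedding $C_K\to C_L$ sends $c$ to $\tilde c$. By Proposition~\ref{prop:embed}, it extends to an embedding $K\to L$ over $\T$, which is elementary. So $c$ and $\tilde c$ have the same type over $\T$, and the first assertion follows by compactness.

For the second, it suffices to show that any $y,\tilde y\in K$ with $y,\tilde y>\T$ have the same type over $\T$. The elements $\sigma^j\log_ny$ dominate $\T$. As in the first case of Proposition~\ref{prop:nested}, their values are $\Q$-linearly independent over $\Gamma_\T$, and they generate an admissible subfield $F$ over $\T$ which has an embedding over $\T$ with $y\mapsto\tilde y$. The values remain independent for the valuation ring $\dot\cO$, so $\dot F=\dot\T$ by Fact~\ref{fact:an}(1). Hence $F$ is good, with $C_F=\R$, and Proposition~\ref{prop:embed} applies again.
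\end{proof}

\subsection{Other composition operators}

\begin{corollary}\label{cor:composition}
Let $g\in\T$ with $g>\R$ and $g\neq x$, and set $\tau f\coloneqq f\circ g$. If $g$ has exponentiality zero, then $(\T_{\anexp},\tau)$ is model complete and satisfies the conclusions of Corollary~\ref{cor:definable}. If $g=\log x$, then $(\T_{\anexp},\tau)$ defines $\Z$.
\end{corollary}
\begin{proof}
If $g$ has exponentiality zero, then by Edgar's solution of Abel's equation~\cite[Section 4]{Ed13}, there is $V>\R$ in $\T$ with $V\circ g=V\pm1$. The map $f\mapsto f\circ V$ is then an isomorphism $(\T_{\anexp},\sigma^{\pm1})\to(\T_{\anexp},\tau)$.

Now let $g=\log x$. Since $\tau$ lowers exponentiality, we have $\tau f\prec f$ for $f\succ1$ and $\tau f\succ f$ for $0\neq f\prec1$. In particular, $\R$ is the fixed field of $\tau$. We claim that
\[
X\ \coloneqq\ \{z>\R:\tau z=\log z\}\ =\ \{\tau^nx:n\in\Z\}.
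\]
Each $z\in X$ commutes with $\log x$ under composition, so $z=(1+\delta)\tau^nx$ for some $n\in\Z$ and $\delta\prec1$, by the definition of exponentiality. Then $\tau(\delta)\tau^{n+1}x=\log(1+\delta)$, which forces $\delta=0$. The other inclusion is clear.

Next, $x\notin(1-2\tau)\T$. Indeed, if $y-2\tau y=x$, then $y\sim x$ and $y=\sum_{j<n}2^j\log_jx+2^n\tau^ny$ for all $n$. So every $\log_jx$ lies in the support of $y$, which is impossible in $\T$. On the other hand, $x-2^n\tau^nx\in(1-2\tau)\T$ for all $n\in\Z$. Therefore,
\[
\big\{c\in\R:x-2^cz\in(1-2\tau)\T\text{ for some }z\in X\big\}\ =\ \Z.\qedhere
\]
\end{proof}

\end{document}
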